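\documentclass[reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}

\begin{document}

\title{Metric spheres that embed quasisymmetrically in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a linearly locally connected metric $2$-sphere embeds quasisymmetrically in $\R^3$ if and only if its Ahlfors regular conformal dimension is less than $3$. More precisely, for $0<\alpha<1$, its $\alpha$-snowflake has a bi-Lipschitz embedding in $\R^3$ if and only if its Assouad dimension is less than $3\alpha$.
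\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Every Riemannian $2$-sphere is conformally equivalent to the round one. For a \textit{metric sphere}, meaning any metric space homeomorphic to $\mathbb{S}^2$, the role of conformal equivalence is played by quasisymmetric equivalence. To uniformize such a space is to find a concrete Euclidean model in its equivalence class. If the round sphere is such a model, the space is called a \textit{quasisphere}. The basic sufficient condition was found by Bonk and Kleiner \cite{BK}.

\begin{thm}[Bonk--Kleiner]\label{thm:BK}
Every Ahlfors $2$-regular, linearly locally connected metric sphere is a quasisphere.
\end{thm}

The regularity assumption is hard to weaken. Quasispheres can be characterized by combinatorial modulus \cite{BK}, by the existence of suitable measures \cite{LRR}, or by smooth approximation \cite{Nta}. However, Romney \cite{Rom} has recently shown that a doubling, linearly locally connected sphere need not be a quasisphere, even if it has finite area and is Loewner. His example starts from a flat surface with pillowcases glued along slits at many scales.

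One is thus led to look for models of the spheres that are not quasispheres. The classical example of a surface with no planar model is the product of a snowflake arc and an interval \cite{Tuk81}, and it sits naturally in $\R^3$. This suggests the following form of the uniformization problem.

\begin{ques}\label{ques}
Which linearly locally connected metric spheres are quasisymmetrically equivalent to surfaces in $\R^3$?
\end{ques}

We give a complete answer. The only obstruction is the Ahlfors regular conformal dimension $\Cdim X$, whose definition is recalled in Section~\ref{sec:background}.

\begin{thm}\label{thm:main}
A linearly locally connected metric sphere $X$ embeds quasisymmetrically in $\R^3$ if and only if $\Cdim X<3$.
\end{thm}

In particular, if the exponent $2$ in Theorem~\ref{thm:BK} is replaced by any $Q<3$, then $X$ still has a model in $\R^3$. No assumption on rectifiable curves, modulus or self-similarity is needed. We deduce Theorem~\ref{thm:main} from a sharp form of Assouad's embedding theorem for spheres. Here $\dim_A$ is the Assouad dimension.

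\begin{thm}\label{thm:snow}
Let $(X,d)$ be a linearly locally connected metric sphere and let $0<\alpha<1$. Then $(X,d^\alpha)$ has a bi-Lipschitz embedding in $\R^3$ if and only if $\dim_A X<3\alpha$.
\end{thm}

In both theorems the necessity is a standard porosity argument, and the content is the existence of the embedding. The exponent $\alpha=1$ must be excluded because of Laakso's example \cite{Laa}.

Assouad \cite{Ass} proved that every snowflake of a doubling space embeds in some $\R^n$. Naor and Neiman \cite{NN} showed that $n$ can be kept bounded as $\alpha\to1$. In these results $n$ depends on the doubling constant. In codimension one, the closest earlier work that we know is that of David and Toro \cite{DT}. They embed the $\alpha$-snowflake of the plane in $\R^3$ for $\alpha$ sufficiently close to $1$. For the round sphere, and hence for the plane by a blow-up argument, Theorem~\ref{thm:snow} gives the full range $2/3<\alpha<1$. In the opposite direction, Meyer \cite{Mey} proved that certain fractal surfaces built from cubes in $\R^3$ are quasispheres. Our surfaces are also built from cubes, but they realize every quasisymmetry class allowed by Theorem~\ref{thm:main}.

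We mention two classes of examples. The first is the pillowcase sphere of \cite{Rom}. When a ball of radius $R$ in it is covered by balls of radius $r$, each intermediate dyadic scale accounts for at most a constant times $(R/r)^2$ of them. Its Assouad dimension is therefore $2$, and so Romney's Loewner sphere embeds quasisymmetrically in $\R^3$. The second consists of the visual spheres of expanding Thurston maps without periodic critical points \cite{BM}. These are doubling and linearly locally connected, and their conformal dimension can be arbitrarily large \cite{HP}. When the orbifold is hyperbolic, Bian and Tan \cite{BT} have recently computed it from the canonical Thurston obstruction. Together with their formula, Theorem~\ref{thm:main} determines which of these spheres can be realized in $\R^3$.

The proof has the shape of a Nash--Kuiper iteration \cite{Nas,Kui}. At each stage, a triangulation of $X$ is realized as a surface in a cubical lattice. Suppose that a finer triangulation is mapped onto this surface, with no triangle stretched beyond the size of a lattice square and at most $V$ triangles over each square. We draw its dual graph on the surface and erect a thin fence along the graph. Each face becomes an open box, much like a pillowcase. The drawing is chosen so that the new surface, in its length metric, is uniformly bi-Lipschitz to the finer triangulation. The cost is that the lattice must be refined by a factor comparable to $V$.

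It remains to make $V$ small. Let $q$ be slightly larger than $\dim_AX$, and let $\delta$ be the ratio of the two scales in $X$. Ideally, $\delta^{-q}$ triangles are spread evenly over $\delta^{-2\alpha}$ squares, so that $V=\delta^{2\alpha-q}$. We can afford a refinement by the factor $\delta^{-\alpha}$, and this is enough when $q<3\alpha$. We come sufficiently close to the ideal distribution by combining discrete harmonic maps with random homeomorphisms. The argument is specific to $\R^3$, and we do not treat targets of higher dimension.

Section~\ref{sec:background} fixes terminology and collects some elementary facts. Fences are constructed in Section~\ref{sec:fences}, and the maps between scales in Section~\ref{sec:scales}. In Section~\ref{sec:proof} we carry out the iteration and prove Theorems~\ref{thm:main} and~\ref{thm:snow}.

\section{Background}\label{sec:background}

The letters $C$ and $c$ denote positive constants that may change from line to line. Unless we say otherwise, they depend only on the constants in the hypotheses of the statement being proved. A length is of \textit{unit size} if it lies between two such constants. The \textit{displacement} of a self-map $\varphi$ of a metric space is $\sup_x d(\varphi(x),x)$.

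\subsection{Metric notions}

An embedding $f$ between metric spaces is \textit{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$, the inequality $d(x,y)\le t\,d(x,z)$ implies $d(f(x),f(y))\le\eta(t)\,d(f(x),f(z))$. An example is the identity map from $(X,d)$ to its \textit{snowflake} $(X,d^\alpha)$.

\begin{defi}
The \textit{Assouad dimension} $\dim_AX$ is the infimum of the exponents $q$ for which there is a constant $C$ such that every ball of radius $R$ is covered by $C(R/r)^q$ balls of radius $r$, for all $r\le R$. The space is \textit{doubling} if $\dim_AX<\infty$. The \textit{conformal dimension} $\Cdim X\in[0,\infty]$ is the infimum of the Assouad dimensions of the quasisymmetric images of $X$.
\end{defi}

For a metric sphere, one obtains the same number by minimizing over Ahlfors regular images only \cite[Theorem 14.16]{Hei}.

\begin{defi}
A metric space $X$ is \textit{linearly locally connected} if there is $\Lambda\ge1$ with the following property. For every ball $B(x,r)$, any two points inside it lie in a continuum contained in $B(x,\Lambda r)$, and any two points outside it lie in a continuum disjoint from $B(x,r/\Lambda)$.
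\end{defi}

This property is a quasisymmetric invariant. For metric spheres it implies \textit{linear local contractibility}: every ball of radius $r\le c\diam X$ is contractible in the concentric ball of radius $Cr$ \cite[Lemma 2.5]{BK}.

\subsection{Complexes}

All triangulations are simplicial. For a triangulation $Y$, we write $|Y|$ for the underlying space with the length metric in which every triangle is equilateral with unit sides. A \textit{square complex} is a sphere glued edge to edge from finitely many unit squares, such that each closed square is embedded and each vertex has degree at least $3$. It also carries its length metric. The \textit{degree} of a complex of either kind is its largest vertex degree, and its \textit{skeleton} is the union of its edges.

\begin{prop}[{\cite[Proposition 6.7]{BK}}]\label{prop:tri}
Let $(X,d)$ be a doubling, linearly locally connected metric sphere. There is an integer $K$ such that, for each $0<r\le\diam X$, the space $X$ has a triangulation $Y(r)$ with these properties: its degree is at most $K$, its triangles have diameter at most $Kr$, and every ball of radius $r$ meets at most $K$ triangles.
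\end{prop}

In \cite{BK} the bounds are stated for edges and vertices, and the vertex set contains a maximal $r$-separated set. The bounds for triangles follow. Indeed, each point of a triangle is joined to some vertex by a continuum of diameter at most $Cr$, and this continuum meets the boundary of the triangle.

We regard the metric of $|Y(r)|$ as a metric $d_r$ on $X$. By doubling and linear local connectedness, for every $A$ there is $C(A)$ such that
\begin{equation}\label{eq:coarse}
d(x,y)\le Ar\ \Rightarrow\ d_r(x,y)\le C(A),\qquad d_r(x,y)\le A\ \Rightarrow\ d(x,y)\le C(A)r.
\end{equation}

\subsection{Standard disks}

We call a closed disk with a length metric \textit{standard} if it is $C$-bi-Lipschitz equivalent to the unit square. Convex plane sets with diameter and inradius of unit size are standard. So are disks glued from a bounded number of unit triangles.

\begin{lemm}\label{lemm:disks}
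The following hold quantitatively. In (2)--(4), all identifications preserve arc length, and we assume that the unused part of the boundary of each standard disk has unit size.
\begin{enumerate}
\item A homeomorphism between the boundaries of two standard disks that changes arc length by a bounded factor extends to a bi-Lipschitz homeomorphism of the disks.
\item Gluing two standard disks along boundary arcs of unit size gives a standard disk.
\item Zipping together two adjacent boundary arcs of a standard disk, starting from their common endpoint, gives a standard disk.
\item Attaching a rectangle to a standard disk along one of the longest sides of the rectangle gives a standard disk.
\end{enumerate}
The arcs in (3) and the rectangle in (4) may be arbitrarily small.
\end{lemm}

\begin{proof}
For (1), identify both disks with the round disk and extend radially. For (2), use (1) to map the disks onto two adjacent squares.

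For (3), let $\ell$ be the length of the arcs. By (1), we may assume that the disk is $[-\ell-1,\ell+1]\times[0,1]$ and that the arcs are $[-\ell,0]$ and $[0,\ell]$ on its lower side. The quotient consists of the left and right halves glued along an arc of length $1+\ell$, so (2) applies.

For (4), we may assume that the disk is $[-1,a+1]\times[-1,0]$ and that the rectangle is $[0,a]\times[0,b]$ with $b\le a$. The boundary of the union is a uniformly bi-Lipschitz image of the circle. The claim follows from Tukia's bi-Lipschitz Schoenflies theorem \cite{Tuk80}.
\end{proof}

\section{Fences}\label{sec:fences}

This section does not involve the space $X$. We show how to fold a triangulated sphere into a thin layer over a square complex, with bounded distortion of lengths. The result is a thick embedding theorem in the spirit of Kolmogorov--Barzdin and Gromov--Guth; see \cite{GG}.

\subsection{Removing crossings}

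The following lemma is a local form of a redrawing argument of Schaefer and \v{S}tefankovi\v{c} \cite{SS}. We include the argument because we need control of the displacement.

\begin{lemm}\label{lemm:redraw}
Let $Z$ be a triangulated sphere or a square complex, of degree at most $D$, with its length metric. Let $Y$ be a topological triangulation of the same sphere whose triangles have diameter at most $L$ in $Z$. Then there is a homeomorphism $\varphi$ of $Z$, with displacement at most $C$, such that the skeleton of $\varphi(Z)$ is transverse to that of $Y$ and crosses each edge of $Y$ at most $C$ times. The vertices of $Z$ are moved by as little as we wish.
\end{lemm}

\begin{proof}
After an arbitrarily small perturbation of $Z$, the skeleta are transverse. Each edge of $Y$ meets at most $\ell=\ell(D,L)$ different edges of $Z$.

Suppose that an edge $a$ of $Y$ is crossed at least $2^\ell$ times. Moving along $a$, record the parity of the number of crossings so far with each edge of $Z$. Two of these parity vectors coincide. Hence some subarc of $a$ has $k>0$ crossings in total and an even number with every edge of $Z$. Choose coordinates on the sphere in which a neighborhood of this subarc is the unit disk, the subarc is the real diameter, and the edges of $Z$ meet the disk in vertical chords.

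For each edge of $Z$, list its chords $c_1,\dots,c_{2m}$ in order along the edge. Let $b_i$ be the subarc between $c_{2i-1}$ and $c_{2i}$. Replace $c_{2i-1}\cup b_i\cup c_{2i}$ by the image of $b_i$ under $z\mapsto1/z$. This image lies in the disk and has the correct endpoints, and the new arcs are disjoint. The new drawing meets the unit circle in $k$ points, so one of the two semicircles contains at most $k/2$ of them. Move this semicircle onto the diameter by an isotopy supported in a slightly larger disk. The number of crossings with $a$ has decreased, and no other edge of $Y$ has gained a crossing.

Repeat until every edge of $Y$ has fewer than $2^\ell$ crossings. The drawing has not changed near the vertices of $Z$, so it is the image of the old drawing under a homeomorphism $\varphi$ of the sphere. Each new edge crosses only edges of $Y$ that the old edge crossed, so it lies within distance $C$ of the old edge. Finally, a point of a new face is joined to some vertex of $Z$ by a path of length at most $2$, and this path meets the boundary of the face. Thus $\varphi$ has displacement at most $C$.
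\end{proof}

\subsection{Boxes}

A \textit{rectilinear polygon} is a polyhedral disk $P$ with flat interior whose corners have angles $\pi/2$ or $3\pi/2$. The \textit{box} $B(P)$ is obtained by gluing the \textit{wall} $\partial P\times[0,1]$ to $P$ along $\partial P\times\{0\}$. The polygon may be very thin, and it may have features at many different scales. The next lemma shows that neither matters once the wall is attached.

\begin{lemm}\label{lemm:box}
If a rectilinear polygon $P$ has at most $L$ corners and perimeter between $1/L$ and $L$, then $B(P)$ is standard.
\end{lemm}

\begin{proof}
First let $P$ be a rectangle. Cut the wall open above one corner to obtain a standard disk. Attach $P$ along a longest side, zip its other three sides in turn, and then zip the cut. By Lemma~\ref{lemm:disks}, the result is standard.

Next, suppose that $P'$ is obtained from $P$ by attaching a rectangle $R$ along one full side $I$ of $R$, and that both perimeters have unit size. We claim that $B(P')$ is $C$-bi-Lipschitz equivalent to $B(P)$. The arc $\partial P\setminus I$ is at least as long as the straight segment $I$, so it has unit size. In the wall of $B(P)$, let $W$ be the trapezoid whose lower base is $I$ and whose upper base is $I$ extended by a small constant $c$ at both ends. In the wall of $B(P')$, take the corresponding trapezoid whose lower base consists of the other three sides of $R$. Let $W'$ be its union with $R$.

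The complements of $W$ and $W'$ in the two boxes are isometric. Both trapezoids are standard. We obtain $W'$ from the second one by attaching $R$ along a longest side and zipping twice, so $W'$ is standard too. By Lemma~\ref{lemm:disks}(1), there is a $C$-bi-Lipschitz map $W\to W'$ that is the natural isometry on $I$ and on the two slanted sides. This proves the claim.

In general, extend the vertical side at each reflex corner of $P$ until it reaches the boundary. This cuts $P$ into at most $C$ rectangles, whose adjacency graph is a tree. Begin with a rectangle of largest perimeter, and add the others in order of distance in the tree. If a new rectangle shares only part of a side with its predecessor, first add the horizontal strip adjacent to this part, and then add the strips above and below. In this way $P$ is built in at most $C$ steps of the kind just considered.
\end{proof}

\subsection{The fence along a graph}

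\begin{defi}
Let $Z$ be a square complex and let $N$ be a multiple of $30$. An \textit{$N$-drawing} in $Z$ is a connected graph $G\subset Z$ whose faces are Jordan domains and which has the following form in each square $[0,1]^2$. It lies in the grid of spacing $3/N$. Outside $[1/5,4/5]^2$, it consists of segments that are perpendicular to the sides and end in their middle thirds.

Let $R$ be the union of the squares of the $1/N$-grid that meet $G$. The \textit{fence surface} of $G$ is
\[
F=\big((Z\setminus R)\times\{0\}\big)\cup\big(\partial R\times[0,\tfrac1{10}]\big)\cup\big(R\times\{\tfrac1{10}\}\big)\subset Z\times\R,
\]
with its length metric. We write $\pr\colon F\to Z$ for the projection.
\end{defi}

The set $R$ is a regular neighborhood of $G$. For a closed face $P$ of $G$, let $P^-$ be the closure of $P\setminus R$. The annulus $P\cap R$ is a union of trapezoids, one along each side of $P^-$. It is therefore $C$-bi-Lipschitz to $\partial P^-\times[0,1/N]$. This has two consequences.

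First, the disk $\pr^{-1}(P)$ is $C$-bi-Lipschitz to $P^-$ with a wall of height $1/10+1/N$ attached, and hence to $B(P^-)$.

Second, we can compress each of these walls linearly onto the annulus $P\cap R$. This gives a $C$-Lipschitz homeomorphism $\sigma\colon F\to Z$, within distance $C$ of $\pr$, such that
\begin{equation}\label{eq:flatten}
\area(\sigma^{-1}(A))\le CN\area(A)\qquad\text{for all Borel sets }A\subset Z.
\end{equation}

A \textit{lattice sphere of mesh $t$} is a topological sphere in $\R^3$ that is a union of $2$-faces of the cubical lattice $t\mathbb Z^3$. After rescaling, it is a square complex of degree at most $6$. Neighborhoods in $\R^3$ are taken with respect to the maximum norm.

\begin{lemm}\label{lemm:lattice}
Let $Z$ be a lattice sphere of mesh $1$, and let $F$ be the fence surface of an $N$-drawing in $Z$. There is a homeomorphism $E$ from $F$ onto a lattice sphere of mesh $1/N$ that is bi-Lipschitz for the length metrics, with an absolute constant. For each $x\in F$, the points $\pr(x)$ and $E(x)$ are joined by a path of length at most $1$ in the closed $1/10$-neighborhood of $Z$.
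\end{lemm}

\begin{proof}
Let $E$ be the identity on $Z\times\{0\}$. We define it on $R\times[0,1/10]$. Over the central part $[1/6,5/6]^2$ of a square with outer unit normal $\nu$, set $E(z,s)=z+s\nu$.

The rest of $R$ consists of strips $I\times\beta$. Here $I$ is an interval in the portion $[3/10,7/10]$ of an edge, and $\beta$ is the cross-section of $Z$ perpendicular to this edge. It consists of two segments of length $1/6$ meeting at a straight or right angle. In the plane of $\beta$, consider the band between $\beta$ and the parallel broken line at distance $1/10$ on the outer side. This band is a union of two trapezoids. Map $\beta\times[0,1/10]$ onto it, bilinearly on each half, and take the product with the identity on $I$.

The definitions agree where they overlap. The regions used for different central parts and different strips have disjoint interiors, because $1/10<1/6<3/10$. They meet $Z$ only at height $0$. Hence $E$ is an embedding. It is given by finitely many formulas that do not depend on $N$, and each is bi-Lipschitz. Since $30$ divides $N$, the set $E(F)$ is a union of faces of the lattice of mesh $1/N$. The required path is $s\mapsto E(\pr(x),s)$.
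\end{proof}

\subsection{Folding a triangulation}

We can now prove the main result of this section. The drawing used in Step 3 is a variant of the book embeddings of graph theory \cite{BeK}.

\begin{prop}\label{prop:fence}
For every $D$ there is $C_0$ with the following property. Let $Y$ be a triangulated sphere and $Z$ a square complex, both of degree at most $D$. Let $u\colon|Y|\to Z$ be a homeomorphism such that each triangle has image of diameter at most $10$, and each square meets the images of at most $V$ triangles. Let $N\ge C_0V$ be a multiple of $30$. Then there are an $N$-drawing in $Z$, with fence surface $F$, and a $C_0$-bi-Lipschitz homeomorphism $g\colon|Y|\to F$ such that $\pr\circ g$ is within distance $C_0$ of $u$.
\end{prop}

\begin{proof}
Constants in this proof depend only on $D$. We use $u$ to regard $Y$ as a triangulation of $Z$. We may compose $u$ with a bounded number of homeomorphisms of $Z$ of bounded displacement. This changes the diameter bound and $V$ only by bounded factors.

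\subsubsection*{Step 1. A common subdivision}
By Lemma~\ref{lemm:redraw}, we may assume that the two skeleta are transverse and that each edge of $Y$ is crossed at most $C$ times. We may also assume that they intersect, by pushing one edge across another if necessary. They then cross at least twice. Their union is thus a $2$-connected graph, whose faces are Jordan domains.

Cut off each corner of each square by a short arc, forming a \textit{corner triangle}. Put a new vertex on every edge that does not belong to a corner triangle. Then cone every face other than the corner triangles from an interior point. We obtain a triangulation $T$ that subdivides both $Y$ and $Z$. It has bounded degree, at most $C$ triangles in each triangle of $Y$, and at most $CV$ triangles in each square.

Let $G$ be the dual graph of $T$. It is trivalent, and its faces are Jordan domains with at most $C$ edges. We call the faces that contain a vertex of $Z$ \textit{corner faces}.

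\subsubsection*{Step 2. Making every edge cross the skeleton}
Fix a square $S$. In the skeleton of $T$ within $S$, choose a spanning forest in which each component has exactly one vertex on $\partial S$. For every interior edge that is not in the forest, add an initial segment of this edge that extends just past its crossing with $G$. The enlarged forest meets every edge of $G$ that is dual to an interior edge of $S$. Its branches are attached to $\partial S$ away from the corners. By sliding the points of attachment slightly, we make all branches, from all squares, disjoint.

Push the skeleton of $Z$ along each branch, so that it follows the boundary of a thin neighborhood of the branch. This is done by a homeomorphism supported in disjoint disks, each contained in two adjacent squares. Apply the inverse homeomorphism to $Y$, $T$ and $G$. Now every edge of $G$ crosses the skeleton of $Z$ once or twice, and the boundaries of the corner faces have gained no crossings.

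Consequently, the components of $G\cap S$ are arcs and tripods with their ends on $\partial S$. We call these ends \textit{terminals}. Each square has at most $CV$ terminals. The two terminals next to a corner of $S$ belong to the same tripod.

\subsubsection*{Step 3. Straightening}
Move the terminals on each edge of $Z$, without changing their order, to distinct points of the $3/N$-grid in the middle third of the edge. In each square $S$, choose a base corner and order the terminals along $\partial S$ starting from it. Each component of $G\cap S$ spans an interval, from its first terminal to its last. Since the components are disjoint, any two such intervals are disjoint or nested. In the nested case, the inner interval contains no terminal of the outer component.

Assign to the components distinct \textit{depths} in $[1/5,1/4]\cap(3/N)\mathbb Z$, so that an outer interval gets a greater depth than an inner one. All these choices are possible if $C_0$ is large. For a component of depth $s$, draw a perpendicular segment of length $s$ inward from each of its terminals. Join these segments by the arc of $\partial[s,1-s]^2$ that runs from the first to the last in the chosen order.

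The arcs and tripods drawn in this way are disjoint. Up to a homeomorphism of $S$ fixing the boundary, a disjoint system of arcs and tripods is determined by the partition of its terminals. Hence a homeomorphism of $Z$ that preserves every square carries $G$ to the new drawing. Apply it to $Y$, $T$ and $G$.

Now $G$ is an $N$-drawing. Each edge of $G$ has at most $C$ bends and length at most $C$. Its length is at least $2/5$, because it crosses the skeleton of $Z$.

\subsubsection*{Step 4. The length metric of the fence surface}
Let $P$ be a face of $G$. If it is not a corner face, then $P^-$ is a rectilinear polygon with a bounded number of corners and perimeter of unit size. By Lemma~\ref{lemm:box}, the disk $\pr^{-1}(P)$ is standard.

Suppose that $P$ is a corner face. In each incident square, with the corner at the origin, it has one of the two forms
\[
\big([0,a]\times[0,s]\big)\cup\big([0,s]\times[0,a']\big),\qquad \big([0,a]\times[0,a']\big)\cup[s,1-s]^2,
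\]
where $a,a'\in[1/3,2/3]$ and $s\in[1/5,1/4]$. The second form occurs at the base corner. These shapes form a compact family of nondegenerate polygons, and the same is true after $R$ is removed. Thus $B(P^-)$ consists of at most $D$ standard disks glued cyclically along arcs of unit size. By Lemma~\ref{lemm:disks}(1), it is $C$-bi-Lipschitz to one of finitely many polyhedral disks. So $\pr^{-1}(P)$ is again standard.

Let $T'$ be the barycentric subdivision of $T$, chosen so that $G$ lies in its skeleton. In $|T'|$, every triangle of $Y$ and every face of $G$ is a standard disk whose edges have unit size. Map edges at constant speed, and extend over faces by Lemma~\ref{lemm:disks}(1). This gives $C$-bi-Lipschitz homeomorphisms $|Y|\to|T'|$ and $|T'|\to F$. The first preserves each triangle of $Y$, and the second takes each face $P$ to $\pr^{-1}(P)$. Their composition is the required map $g$.
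\end{proof}

\section{Maps between scales}\label{sec:scales}

In this section, $(X,d)$ is a doubling, linearly locally connected metric sphere, with the triangulations $Y(r)$ and metrics $d_r$ of Section~\ref{sec:background}. It is essential that the constants $C$ and $c$ do not depend on the scale $r$ or on the ratio $\delta$ between scales.

\subsection{A contracting homeomorphism}

A partition of unity gives a map $|Y(\delta r)|\to|Y(r)|$ that shrinks triangles to size $C\delta$. We need a homeomorphism with this property. To obtain one, we use the following extension of Tutte's embedding theorem, due to Colin de Verdi\`ere \cite{CdV}; see also \cite{LWZ}.

\begin{thm}\label{thm:tutte}
Let $T$ be a triangulation of a closed orientable hyperbolic surface, with positive weights on its edges. Consider a map from the skeleton of $T$ to the surface that is homotopic to the inclusion and geodesic on each edge. Suppose that it is \textit{balanced}: at every vertex, the weighted sum of the initial velocities of the incident edges, each parametrized by $[0,1]$, is zero. Then the map is an embedding, and it extends to a homeomorphism of the surface that takes every triangle to a geodesic triangle.
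\end{thm}

\begin{prop}\label{prop:contract}
For all $0<r\le\diam X$ and $0<\delta<1$, there is a homeomorphism $\pi$ of $(X,d_r)$, with displacement at most $C$, that takes every triangle of $Y(\delta r)$ to a set of diameter at most $C\delta$.
\end{prop}

\begin{proof}
We use three small constants $\varepsilon_1\gg\varepsilon_2\gg\varepsilon_3$, chosen in this order and depending only on $X$. If $\delta\ge\varepsilon_3$, the identity works by \eqref{eq:coarse}. So assume that $\delta<\varepsilon_3$. Distances in $X$ refer to the metric $d$.

\subsubsection*{Step 1. A hyperbolic structure}
We first separate the vertices of $Y(r)$. Since $X$ is connected, every ball of radius $r$ contains at least $c/\varepsilon_1$ points that are $4\varepsilon_1r$-separated and are not vertices. Every ball of radius $3r$ contains a bounded number of vertices. If $\varepsilon_1$ is small, a greedy choice therefore gives for each vertex $z$ a new point $z'\in B(z,r)$ such that the new points are $2\varepsilon_1r$-separated.

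Join $z$ to $z'$ by an arc of diameter at most $Cr$ that avoids all other old and new points. Divide the arcs into a bounded number of disjoint families. Slide the vertices along their arcs, one family at a time, by homeomorphisms supported in thin neighborhoods of the arcs. Then apply Lemma~\ref{lemm:redraw} to the resulting triangulation and $Y(\varepsilon_2r)$. Altogether, a homeomorphism of displacement at most $Cr$ carries $Y(r)$ to a triangulation $Y'$ with $\varepsilon_1r$-separated vertices, whose skeleton crosses each edge of $Y(\varepsilon_2r)$ at most $C$ times.

Let $n_0=2K!$, and realize each triangle of $Y'$ as an equilateral hyperbolic triangle with angles $2\pi/n_0$. A vertex $z$ becomes a cone point of integer order $n_0/\deg z\ge2$. This identifies $X$ with a hyperbolic orbifold $\HH/\Gamma$. The orbifold metric $d_O$ is $C$-bi-Lipschitz equivalent to that of $|Y'|$. By \eqref{eq:coarse}, it suffices to prove the proposition with $d_O$ in place of $d_r$.

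We claim the following.
\begin{itemize}
\item[($*$)] If $A\subset X$ is a continuum of diameter at most $\varepsilon_2r$, then each component of its preimage in $\HH$ has hyperbolic diameter at most $C$.
\end{itemize}
Let $W$ be the union of the triangles of $Y(\varepsilon_2r)$ that meet $A$. It lies in a ball of radius $(K+2)\varepsilon_2r$. If $\varepsilon_2$ is small, the concentric ball that is $\Lambda$ times larger contains at most one cone point. All points outside the larger ball lie in a single component $U$ of $X\setminus W$. The nonseparating continuum $X\setminus U$ has a disk neighborhood containing at most one cone point. Each component of the preimage of this disk covers it with degree at most $n_0$. Moreover, the skeleta of $Y'$ and $Y(\varepsilon_2r)$ cut $W$ into at most $C$ pieces. Each lift of a piece lies in one lifted triangle of $Y'$. Hence a component of the preimage of $W$ is covered by at most $Cn_0$ such triangles. This proves ($*$).

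\subsubsection*{Step 2. A contracting map that need not be injective}
Let $T$ be obtained from $Y(\delta r)$ by inserting the cone points as vertices, using stellar subdivisions. If $\varepsilon_3$ is small, the cone points are far apart in $T$; in particular, no two are adjacent. Let $\widetilde T$ be the lift of $T$ to $\HH$. A $\Gamma$-equivariant map $v$ from the vertices of $\widetilde T$ to $\HH$ assigns to each edge $e$ of $T$ a length $\ell_e(v)$, namely the distance between the images of the endpoints of a lift of $e$. We construct such a map $v$ with two properties.
\begin{itemize}
\item[(a)] Every edge satisfies $\ell_e(v)\le C\delta$.
\item[(b)] Every vertex $y$ of $T$ is joined to a cone point in $B(y,Cr)$ by an edge path whose total $v$-length is at most $C$.
\end{itemize}
Property (b) does not follow from (a), since $X$ need not be quasiconvex.

Choose a maximal $\varepsilon_3r$-separated set $\{x_i\}$ of vertices of $T$. By linear local connectedness, there is a connected subgraph $S_i$ of diameter at most $C\varepsilon_3r$ that contains all vertices in $B(x_i,\varepsilon_3r)$. Put $n=\lfloor\varepsilon_3/\delta\rfloor$. Let $N_i$ be the subgraph spanned by the vertices at graph distance at most $n$ from $S_i$, and set
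\[
\chi_i(y)=\max\{0,\,1-\dist_T(y,S_i)/n\}.
\]
The graph $N_i$ is connected, and its diameter is at most $\varepsilon_2r$ if $\varepsilon_3$ is small. Each $N_i$ meets a bounded number of the others. Color them with a bounded number of colors so that intersecting graphs have different colors, and number them color by color. Then every sequence $i_1>i_2>\cdots$ in which consecutive graphs intersect has bounded length.

If $\widetilde y$ is a lift of a vertex $y\in N_i$, let $p_i(\widetilde y)$ be the circumcenter of the component of the preimage of $N_i$ that contains $\widetilde y$. This choice is equivariant. By ($*$), the point $p_i(\widetilde y)$ is within distance $C$ of $\widetilde y$. To define $v(\widetilde y)$, start at $\widetilde y$ and go through the indices with $\chi_i(y)>0$ in decreasing order. At index $i$, move the fraction $\chi_i(y)$ of the way toward $p_i(\widetilde y)$ along the geodesic. Since $\chi_i(y)=1$ for some $i$, the starting point is immaterial.

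For adjacent vertices $\widetilde y$ and $\widetilde y'$, run both procedures from the starting point $\widetilde y$. At most $C$ indices are involved. For each of them, $p_i(\widetilde y)=p_i(\widetilde y')$ and $|\chi_i(y)-\chi_i(y')|\le C\delta$. By convexity of the hyperbolic metric, each step increases the distance between the two moving points by at most $C\delta$. This proves (a). Observe also that $\ell_e(v)=0$ if $e$ lies in $S_i$ and meets no $N_j$ with $j<i$.

To prove (b), start at a vertex $y\in N_i$. Walk to $S_i$ in at most $n$ steps, which costs $v$-length at most $C$. Then walk within $S_i$ toward $x_i$, stopping if a vertex of some $N_j$ with $j<i$ is reached. All edges of this second walk, except possibly the last, have $v$-length zero. If we stopped in $N_j$, repeat with $j$ in place of $i$. After a bounded number of repetitions, we arrive at one of the points $x_j\in B(y,Cr)$ at total cost at most $C$.

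Now take an edge path of diameter at most $Cr$ from $y$ to a cone point. By the preceding paragraph, its vertices are covered by at most $C$ balls of radius $C$ in the path pseudometric defined by the lengths $\ell_e(v)$. Consecutive vertices are at distance at most $C$ in this pseudometric. Hence the same is true of the two endpoints, with a larger constant. This proves (b).

\subsubsection*{Step 3. Passing to a homeomorphism}
For large $p$, let $u$ minimize
\[
\Phi(u)=\sum_e\exp\big(p\,(\ell_e(u)^2-\ell_e(v)^2)\big)
\]
among equivariant maps, where the sum is over the edges of $T$. A minimizer exists because $T$ is finite and connected and equivariant maps fix the lifts of the cone points. If $T$ has $k$ edges, then $\Phi(u)\le\Phi(v)=k$, and so
\[
\ell_e(u)^2\le\ell_e(v)^2+p^{-1}\log k .
\]
We take $p$ so large that $u$ also satisfies (a) and (b).

Give each edge the weight equal to its term in $\Phi(u)$. The first variation shows that $u$ is balanced at the lifts of ordinary vertices. At a lift of a cone point, the weighted sum is invariant under a nontrivial rotation, so it vanishes as well.

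By Selberg's lemma, $\Gamma$ has a torsion-free subgroup $\Gamma_0$ of finite index. The triangulation $\widetilde T/\Gamma_0$ is simplicial, since no two cone points are adjacent. Theorem~\ref{thm:tutte}, applied on $\HH/\Gamma_0$, shows that $u$ defines a geodesic triangulation of $\HH$ isomorphic to $\widetilde T$. Extend $u$ equivariantly over edges and triangles. It descends to a homeomorphism $\pi$ of $X$ that fixes the cone points.

By (a), the image of each triangle has $d_O$-diameter at most $C\delta$. By (b), for each vertex $y$, both $y$ and $\pi(y)$ are within $d_O$-distance $C$ of the same cone point. Hence $\pi$ has bounded displacement.
\end{proof}

\subsection{Spreading the triangles}

The map $\pi$ may crowd many triangles together. We correct this with a random perturbation.

\begin{lemm}\label{lemm:random}
Let $Y$ be a triangulated sphere of degree at most $K$. There is a random $C$-bi-Lipschitz homeomorphism $\theta$ of $|Y|$, with displacement at most $C$, that is determined by independent random variables $\omega_z$ indexed by the vertices. For each point $a$, the position $\theta(a)$ depends only on the variables at vertices within distance $C$ of $a$, and its law has density at most $C$ with respect to area.
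\end{lemm}

\begin{proof}
Let $b_z$ be the barycentric coordinate of the vertex $z$. Identify the star of $z$ with the unit disk by a $C$-bi-Lipschitz chart. Let $\omega_z$ be uniformly distributed in a plane disk of small radius $c$ about the origin. Define $\theta_z$ in the chart by
\[
\theta_z(x)=x+\min\{1,4b_z(x)\}\,\omega_z,
\]
and as the identity outside the star. Color the vertices with $K+1$ colors so that open stars of the same color are disjoint. Let $\theta$ be the composition of the maps $\theta_z$, taken color by color.

If $c$ is small, each $\theta_z$ is bi-Lipschitz, and no partial composition changes any $b_z$ by more than $1/12$. Given $a$, choose $z$ with $b_z(a)\ge1/3$. Then $\theta_z$ acts on the current image of $a$ as translation by $\omega_z$. Conditioning on all the other variables gives the density bound. The remaining assertions follow because there are only $K+1$ colors.
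\end{proof}

A single perturbation controls only the expected number of triangles at each place. To get a bound everywhere, we arrange that many independently perturbed pieces lie over each square. We then pass through the intermediate scales one at a time, flattening a fence surface at each step.

\begin{prop}\label{prop:spread}
Suppose that $0<\alpha<1$ and $\dim_AX<3\alpha$. There is $C_1$ such that the following holds for every sufficiently large integer $\lambda$, with $\delta=\lambda^{-1/\alpha}$ and some $V_0=V_0(\lambda)$. For all $0<r\le\diam X$ and $m\ge1$, there is a homeomorphism $u$ of $X$ such that:
\begin{enumerate}
\item the displacement of $u$ in the metric $d_r$ is at most $C_1$;
\item in the metric $\lambda^md_r$, each triangle of $Y(\delta^mr)$ has image of diameter at most $C_1\delta\lambda$;
\item in the metric $\lambda^md_r$, each unit ball meets at most $C_1V_0(\lambda/2)^m$ of these images.
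\end{enumerate}
\end{prop}

\begin{proof}
Fix $q$ with $\dim_AX<q<3\alpha$. Constants in this proof do not depend on $\lambda$. Write $Y_j=Y(\delta^jr)$ and $V_j=V_0(\lambda/2)^j$.

Cut each triangle of $Y_0$ into three quadrilaterals. This gives a square complex $Z_0$ on $X$ whose metric is bi-Lipschitz equivalent to $d_r$. Let $Z_j$ be obtained by subdividing each square of $Z_0$ into $\lambda^{2j}$ squares and multiplying the metric by $\lambda^j$. The degrees of these complexes are uniformly bounded.

We construct homeomorphisms $u_j\colon|Y_j|\to Z_j$ that satisfy the hypotheses of Proposition~\ref{prop:fence} with $V=V_j$. Let $u_0$ be the identity, which is admissible if $V_0$ is large. Given $u_j$, apply Proposition~\ref{prop:fence} with $N$ comparable to $V_j$, and set $f=\sigma\circ g\colon|Y_j|\to Z_j$. This is a $C$-Lipschitz homeomorphism within distance $C$ of $u_j$. By \eqref{eq:flatten},
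\begin{equation}\label{eq:density}
\area(f^{-1}(A))\le CV_j\area(A)\qquad\text{for all Borel sets }A\subset Z_j.
\end{equation}
Let $\pi$ be given by Proposition~\ref{prop:contract} at scale $\delta^jr$, and let $\theta$ be given by Lemma~\ref{lemm:random} for $Y_j$. Define
\[
u_{j+1}=f\circ\theta\circ\pi .
\]
This map is within distance $C$ of $u_j$ in $Z_j$. It takes each triangle of $Y_{j+1}$ to a set of diameter at most $C\delta\lambda$ in $Z_{j+1}$. Since $\alpha<1$, this is at most $1$ when $\lambda$ is large. It remains to choose $\theta$ so that each square of $Z_{j+1}$ meets at most $V_{j+1}$ images.

For each triangle $\Delta$ of $Y_{j+1}$, fix a point $a_\Delta\in\pi(\Delta)$. The displacement of $\pi$ is bounded and $q>\dim_AX$. Hence each unit ball of $|Y_j|$ contains at most $C\delta^{-q}$ of these points. For a square $S$ of $Z_{j+1}$, let $\xi_S$ be the number of triangles $\Delta$ for which $f(\theta(a_\Delta))$ is within distance $1$ of $S$ in $Z_{j+1}$. Then $S$ meets at most $\xi_S$ images. The neighborhood in question has area at most $C\lambda^{-2}$ in $Z_j$. Lemma~\ref{lemm:random} and \eqref{eq:density} therefore give
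\[
\mathbb E\,\xi_S\le C\delta^{-q}\lambda^{-2}V_j .
\]

The variable $\xi_S$ depends only on those $\omega_z$ for which $u_j(z)$ is within distance $C$ of $S$ in $Z_j$. There are at most $CV_j$ of them, and changing one changes $\xi_S$ by at most $C\delta^{-q}$. The bounded differences inequality \cite{McD} yields
\[
\mathbb P\big(\xi_S\ge\mathbb E\,\xi_S+\delta^{-q}\lambda^{-2}V_j\big)\le\exp(-cV_j\lambda^{-4})\le\exp(-cV_0\lambda^{-4}).
\]
Each of these events shares variables with at most $C\lambda^2$ others. Choose $V_0$ so large that
\[
e\,(C\lambda^2+1)\exp(-cV_0\lambda^{-4})\le1.
\]
By the Lov\'asz local lemma \cite[Chapter 5]{AS}, there is a choice of $\theta$ for which none of the events occurs. For this choice,
\[
\xi_S\le C\lambda^{q/\alpha-2}V_j\le\tfrac12\lambda V_j=V_{j+1}
\]
for all $S$, provided that $\lambda$ is large. Here we have used $q<3\alpha$.

This completes the induction. The map $u=u_m$ satisfies (2) and (3), and its displacement in $Z_0$ is at most $C\sum_j\lambda^{-j}\le2C$.
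\end{proof}

\section{Embedding in $\R^3$}\label{sec:proof}

\subsection{Construction of the embedding}

Let $(X,d)$ be a linearly locally connected metric sphere with $\dim_AX<3\alpha$, where $0<\alpha<1$. Normalize so that $\diam X=1$. We will choose a multiple $\lambda$ of $30$ and an integer $m$. Set
\[
\delta=\lambda^{-1/\alpha},\qquad M=\lambda^m,\qquad r_k=\delta^{mk},\qquad t_k=M^{-k}=r_k^\alpha .
\]

\begin{lemm}\label{lemm:iterate}
For suitable $\lambda$, $m$, $L$ and $A$, there are lattice spheres $\Sigma_k$ of mesh $t_k$ and homeomorphisms $w_k\colon X\to\Sigma_k$, $k\ge0$, with the following properties.
\begin{enumerate}
\item The map $w_k$ is $L$-bi-Lipschitz from $(X,Md_{r_k})$ to $t_k^{-1}\Sigma_k$ with its length metric.
\item For each $x\in X$, the points $w_k(x)$ and $w_{k+1}(x)$ are joined by a path of length at most $At_k$ in the closed $t_k/10$-neighborhood of $\Sigma_k$.
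\end{enumerate}
\end{lemm}

\begin{proof}
Fix a bi-Lipschitz homeomorphism from $|Y(1)|$ onto the boundary of the unit cube. Let $C_0$ be the constant of Proposition~\ref{prop:fence} for $D=\max\{K,6\}$. Choose $L$ larger than the constant of this homeomorphism, and larger than $C_0$ times the absolute constant of Lemma~\ref{lemm:lattice}. Thus $L$ is independent of $\lambda$ and $m$. Next choose $\lambda$ so large that Proposition~\ref{prop:spread} applies and $LC_1\delta\lambda\le10$. Let $\Sigma_0=\partial[0,M]^3$, and let $w_0$ be the fixed homeomorphism, rescaled.

Suppose that $w_k$ has been constructed. Let $u$ be given by Proposition~\ref{prop:spread} with $r=r_k$, and consider
\[
w_k\circ u\colon|Y(r_{k+1})|\to Z=t_k^{-1}\Sigma_k .
\]
Each triangle has image of diameter at most $LC_1\delta\lambda\le10$. The preimage under $w_k$ of a square has diameter at most $2L$ in the metric $Md_{r_k}$, so it is covered by a bounded number of unit balls. Hence each square meets at most
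\[
V=CV_0(\lambda/2)^m=CV_02^{-m}M
\]
images of triangles. We fix $m$, independently of $k$, so large that $C_0V\le M$.

Apply Proposition~\ref{prop:fence} with $N=M$, and then Lemma~\ref{lemm:lattice}. Let $w_{k+1}$ be the map $E\circ g$, scaled by $t_k$, and let $\Sigma_{k+1}$ be its image. This is a lattice sphere of mesh $t_k/M=t_{k+1}$. Property (1) holds with the same $L$, because the bi-Lipschitz constant of $E\circ g$ does not depend on that of $w_k$.

In $Z$, the distance from $w_k(x)$ to $w_k(u(x))$ is at most $LMC_1$. The distance from there to $\pr(g(x))$ is at most $C_0$. Following these two paths and then the path from Lemma~\ref{lemm:lattice} gives (2).
\end{proof}

\begin{prop}\label{prop:sufficient}
The maps $w_k$ converge to a bi-Lipschitz embedding $w\colon(X,d^\alpha)\to\R^3$.
\end{prop}

\begin{proof}
From now on, constants may depend on $\lambda$ and $m$. Concatenate the paths in Lemma~\ref{lemm:iterate}(2). It follows that the maps $w_k$ converge uniformly to a map $w$, and that $w_k(x)$ is joined to $w(x)$ by a path of length at most $2At_k$. Since $\sum_{j\ge k}t_j/10<t_k/9$, this path lies in the $t_k/9$-neighborhood of $\Sigma_k$.

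If $d(x,y)\le r_k$, then $d_{r_k}(x,y)\le C$ by \eqref{eq:coarse}. Lemma~\ref{lemm:iterate}(1) then gives
\begin{equation}\label{eq:upper}
d(x,y)\le r_k\ \Rightarrow\ |w(x)-w(y)|\le Ct_k .
\end{equation}

Conversely, suppose that $|w(x)-w(y)|\le t_k/9$. Then $w_k(x)$ and $w_k(y)$ are joined by a path of length at most $Ct_k$ in the $2t_k/9$-neighborhood of $\Sigma_k$. Divide this path into at most $C$ pieces of length at most $t_k/9$, and replace each division point by a nearest point of $\Sigma_k$. In the maximum norm, consecutive points are now at distance at most $5t_k/9<t_k$. They therefore lie in intersecting squares of $\Sigma_k$. Hence $w_k(x)$ and $w_k(y)$ are at distance at most $Ct_k$ in the length metric of $\Sigma_k$. By Lemma~\ref{lemm:iterate}(1) and \eqref{eq:coarse},
\begin{equation}\label{eq:lower}
|w(x)-w(y)|\le t_k/9\ \Rightarrow\ d(x,y)\le Cr_k .
\end{equation}

The sequence $(r_k)$ is geometric, $r_0=\diam X$, and $t_k=r_k^\alpha$. Thus \eqref{eq:upper} and \eqref{eq:lower} show that $|w(x)-w(y)|$ is comparable to $d(x,y)^\alpha$.
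\end{proof}

\subsection{Necessity of the dimension bound}

\begin{lemm}\label{lemm:porous}
A linearly locally connected sphere $S\subset\R^3$, with the Euclidean distance, satisfies $\dim_AS<3$.
\end{lemm}

\begin{proof}
By \cite[Theorem 5.2]{Luu}, it suffices to show that $S$ is porous. This means that, for some $\varepsilon>0$, every cube of side $r$ contains a ball of radius $\varepsilon r$ disjoint from $S$. If this fails, then for arbitrarily small $\varepsilon$ there is a cube $Q$ of some side $r$ that lies in the $\varepsilon r$-neighborhood of $S$. In particular, $r\le2\diam S$.

Triangulate $Q$ with mesh at most $\varepsilon r$, and send each vertex to a nearest point of $S$. By linear local contractibility, this map extends over the edges, triangles and tetrahedra to a continuous map $h\colon Q\to S$ with $|h(x)-x|\le C\varepsilon r$. If $\varepsilon$ is small, Brouwer's theorem shows that $h(Q)$ contains a neighborhood of the center of $Q$. This is impossible, since $S$ has topological dimension $2$.
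\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:snow}]
The sufficiency is Proposition~\ref{prop:sufficient}. For the necessity, a bi-Lipschitz image of $(X,d^\alpha)$ is linearly locally connected and has Assouad dimension $\alpha^{-1}\dim_AX$. If it lies in $\R^3$, this number is less than $3$ by Lemma~\ref{lemm:porous}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\Cdim X<3$. Then $X$ is quasisymmetrically equivalent to a sphere $(X',d')$ with $\dim_AX'<3$, and $X'$ is linearly locally connected. Choose $\alpha<1$ with $\dim_AX'<3\alpha$. By Theorem~\ref{thm:snow}, the $\alpha$-snowflake of $X'$ has a bi-Lipschitz embedding in $\R^3$. The induced embedding of $X$ is quasisymmetric.

Conversely, a quasisymmetric image of $X$ in $\R^3$ is linearly locally connected. By Lemma~\ref{lemm:porous}, its Assouad dimension is less than $3$. Hence $\Cdim X<3$.
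\end{proof}

\end{document}
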